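# The Vanishing Moment Method for Convex Conservation Laws and Hamilton–Jacobi Equations in One Dimension: Uniform Bounds and Optimal Rates of Convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** The vanishing moment method of Feng and Neilan selects a solution of a nonlinear equation by adding a small multiple of a higher order operator and passing to the limit. For a one-dimensional Hamilton–Jacobi equation it leads to the hyperviscous conservation law $u_t+f(u)_x+\varepsilon(-1)^s\partial_x^{2s}u=0$, $s\ge2$, which has no maximum principle. Tadmor showed in 2004 that, for convex $f$, its solutions converge to the entropy solution *if* they are bounded uniformly in $\varepsilon$. We prove this bound, uniformly in time, for every $s\ge2$, all bounded data, and every flux with $f''$ between two positive constants. We also prove that the potentials converge at the rate $\varepsilon^{1/(2s-1)}$, uniformly in space and time, and that the solutions converge at the rate $\varepsilon^{1/(4s-2)}$ in $L^2_{\rm loc}$. Neither rate can be improved when a shock is present. The main tool is an exponentially weighted energy that replaces the comparison principle.

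## 1. Prelude

### 1.1. Introduction

A scalar conservation law in one space dimension has the form
$$u_t+f(u)_x=0,\qquad u(\cdot,0)=u_0. \tag{1.1}$$
Its potential $U$, with $U_x=u$, satisfies the Hamilton–Jacobi equation
$$U_t+f(U_x)=0. \tag{1.2}$$
These equations occur in gas dynamics, traffic flow, front propagation and optimal control. We consider uniformly convex fluxes, such as

- *the Burgers flux* $f(u)=u^2/2$;
- *any $C^2$ flux with $f''>0$ on the closed interval spanned by the values of $u_0$*, continued quadratically outside that interval.

Classical solutions break down in finite time, and weak solutions are not unique. The relevant ones are the entropy solution of (1.1) and the viscosity solution of (1.2) [4]. Both are limits of the equations obtained by adding $-\varepsilon\partial_x^2$. That approximation is well understood because it obeys a comparison principle. For (1.2) with uniformly convex $f$, its optimal rate is $\varepsilon|\log\varepsilon|$ [3].

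Second order viscosity limits accuracy in smooth regions, so in computations it is often replaced by *hyperviscosity*:
$$u^\varepsilon_t+f(u^\varepsilon)_x+\varepsilon(-1)^s\partial_x^{2s}u^\varepsilon=0,\qquad u^\varepsilon(\cdot,0)=u_0, \tag{1.3}$$
$$U^\varepsilon_t+f(U^\varepsilon_x)+\varepsilon(-1)^s\partial_x^{2s}U^\varepsilon=0. \tag{1.4}$$
For $s=2$, (1.4) is the vanishing moment method of Feng and Neilan [9, 10], applied to a first order equation. They developed it for fully nonlinear second order elliptic problems and did not study (1.3) or (1.4).

Three difficulties appear when $s\ge2$. First, the solution can overshoot the range of its data, and repeated overshoots might accumulate. Second, only the quadratic entropy is visibly dissipated. Third, no $BV$ bound or one-sided Lipschitz bound is available, and the standard error estimates, such as [14], need one.

Several results are nevertheless known. Panov [15] and De Lellis, Otto and Westdickenberg [6] showed that one entropy inequality suffices for a convex flux. Tadmor [18] proved that $u^\varepsilon$ converges to the entropy solution under the hypothesis
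$$\sup_{\varepsilon}\|u^\varepsilon\|_{L^\infty}<\infty. \tag{1.5}$$
A hypothesis of the same kind appears in the theory of spectral viscosity [17]. For the periodic Burgers equation, the $L^4$ estimates of Giacomelli and Otto [11] offer a route to qualitative convergence without (1.5), but give no pointwise bound. Lamy and Otto [13] made the theorem of [6] quantitative for bounded weak solutions. Fourth order limits of other one-dimensional problems are treated by Bellettini, Bertini, Mariani and Novaga [1] and by Caselli, Freguglia and Picenni [2]. To our knowledge, (1.5) has remained unproved for general bounded data even when $s=2$ and $f(u)=u^2/2$, and the optimal rate of convergence has not been determined.

The first goal of this paper is to prove (1.5) in the form
$$\sup_{\varepsilon>0}\ \sup_{t>0}\|u^\varepsilon(t)\|_\infty\le C\|u_0\|_\infty .$$
The second goal is to find the exact rates of convergence of $U^\varepsilon$ and $u^\varepsilon$.

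From [10] we take the viewpoint of higher order regularization. That work also passes between an equation and its once-integrated form, and uses duality to estimate the regularization error. The maximum principle that Feng and Neilan recover through radial symmetry has no counterpart here. We use instead the energy $\int e^{-w/\delta}w_x^2\,dx$, where $w$ is the difference between $U^\varepsilon$ and a test solution of (1.2). Its coercive quartic term is the one found in [6], and exponential weights for higher order operators are familiar from the work of Davies [5].

Section 2 formulates and normalizes the approximations. Section 3 compares a bounded approximation with the viscosity solution. Section 4 contains the main theorems, and Section 5 some concluding comments.

### 1.2. Preliminaries

Throughout, $s\ge2$ is an integer and $\mathcal L=(-1)^s\partial_x^{2s}$. Integrals without limits are taken over $\mathbb R$.

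**Assumption (A).**

**[A1]** $f\in C^2(\mathbb R)$ and $0<a\le f''\le b<\infty$. We put $\kappa=b/a$.

**[A2]** $u_0\in L^\infty(\mathbb R)$. We put $U_0(x)=\int_0^xu_0$.

Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on $s$ and $\kappa$.

The kernel of $e^{-t\mathcal L}$ is $K_t(x)=t^{-1/(2s)}K(t^{-1/(2s)}x)$, where $\widehat K(\xi)=e^{-\xi^{2s}}$. It has integral one, and $K$ and its derivatives decay faster than any exponential.

Let $f^*$ be the Legendre transform of $f$. For Lipschitz $V$, the Hopf–Lax formula is
$$S_tV(x)=\min_y\Big\{V(y)+tf^*\Big(\frac{x-y}{t}\Big)\Big\}. \tag{1.6}$$
The operators $S_t$ form an order preserving semigroup and commute with the addition of constants. The viscosity solution of (1.2) is $S_tU_0$, and its $x$-derivative $u$ is the entropy solution of (1.1). It satisfies Oleinik's inequality $\partial_xf'(u)\le1/t$. See [7, §§3.3, 3.4, 10.3].

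## 2. Formulation of the vanishing moment approximations

In this section we define the approximations and scale out their parameters.

**Definition 2.1.** A *solution* of (1.3) on $[0,T]$ is a bounded measurable function satisfying
$$u^\varepsilon(t)=K_{\varepsilon t}*u_0-\int_0^t\partial_xK_{\varepsilon(t-t')}*f(u^\varepsilon(t'))\,dt'. \tag{2.1}$$
Its *potential* is
$$U^\varepsilon(t)=K_{\varepsilon t}*U_0-\int_0^tK_{\varepsilon(t-t')}*f(u^\varepsilon(t'))\,dt'. \tag{2.2}$$

The contraction mapping principle gives a unique solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, the solution is unbounded there. By parabolic regularity, $u^\varepsilon_t$ and $\partial_x^ju^\varepsilon$, $j\le2s$, are continuous and bounded on $\mathbb R\times[t_1,T]$ for $0<t_1<T<T^*$. The potential solves (1.4) for $t>0$ and tends uniformly to $U_0$ as $t\to0$. Formulas (2.1) and (2.2) can be restarted at any time.

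Suppose that $|u^\varepsilon|\le M$ on $\mathbb R\times[0,T]$. Set $\ell=(\varepsilon/(aM))^{1/(2s-1)}$ and define $\widetilde U$ by
$$U^\varepsilon(x,t)=M\ell\,\widetilde U\Big(\frac{x-f'(0)t}{\ell},\frac{aMt}{\ell}\Big)-f(0)t. \tag{2.3}$$
Then $\widetilde U$ solves (1.4) with $\varepsilon=1$ and with the flux $(f(Mv)-f(0)-f'(0)Mv)/(aM^2)$. The same substitution maps the viscosity solution to the viscosity solution for the new flux.

**Definition 2.2.** A flux is *normalized* if $f(0)=f'(0)=0$ and $1\le f''\le\kappa$. A solution on $[0,T]$ is *normalized* if its flux is normalized, $\varepsilon=1$, and its modulus is at most one.

In Section 3, $u$ and $U$ denote a normalized solution and its potential. From (2.1) and (2.2),
$$\|U(t)-U(t')\|_\infty\le C(1+|t-t'|),\qquad \|u_x(t)\|_\infty\le C\quad(t\ge1). \tag{2.4}$$
The second bound uses $\|\partial_x^2K_t\|_{L^1}=Ct^{-1/s}$, which is integrable near $t=0$.

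For a normalized flux, $0<(f^*)''\le1$. If $V$ has Lipschitz constant $m\le1$, then $S_tV$ is $m$-Lipschitz and
$$V-\tfrac{\kappa}{2}m^2t\le S_tV\le V. \tag{2.5}$$
Moreover, every minimizer in (1.6) satisfies $(x-y)/t\in f'([-1,1])$.

## 3. Comparison with the viscosity solution

This section shows that a normalized potential stays within a fixed distance of $S_tU_0$, however large $T$ is. The upper estimate follows by duality. The lower estimate is first proved with a logarithmic loss, which is then removed.

### 3.1. The upper estimate

**Lemma 3.1.** *For $0\le t_1<t_2\le T$ we have $U(t_2)\le S_{t_2-t_1}U(t_1)+C$.*

*Proof.* Fix $x_1,x_2\in\mathbb R$ and put
$$q=\frac{x_2-x_1}{t_2-t_1},\qquad \ell(t)=\big(1+\min\{t-t_1,t_2-t\}\big)^{1/(2s)},\qquad \xi=\frac{x-x_1-q(t-t_1)}{\ell(t)}.$$
Let $\psi=\ell^{-1}G(\xi)$, where $G$ is the standard Gaussian density. Then
$$\psi_t=-\partial_x\big((q+\dot\ell\xi)\psi\big),\qquad (-1)^s\partial_x^{2s-1}\psi=\ell^{1-2s}P(\xi)\psi,$$
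with $P$ an odd polynomial. Testing (1.4) with $\psi$ gives
$$\frac d{dt}\int\psi U=\int\psi\,[(q+\eta)u-f(u)]\le\int\psi f^*(q+\eta),\qquad \eta=\dot\ell\xi+\ell^{1-2s}P(\xi).$$
We have $\int\psi\eta=0$ and $|\dot\ell|\le\ell^{1-2s}$. Hence the right-hand side is at most $f^*(q)+C\ell^{2-4s}$. Since $s\ge2$,
$$\int_{t_1}^{t_2}\ell^{2-4s}\,dt\le2\int_0^\infty(1+\theta)^{-2+1/s}\,d\theta<\infty .$$
At $t=t_i$ we have $\ell=1$, so $|\int\psi U-U(x_i,t_i)|\le1$. Therefore
$$U(x_2,t_2)\le U(x_1,t_1)+(t_2-t_1)f^*(q)+C,$$
and we minimize over $x_1$. ∎

**Remark 3.2.** The density $\psi$ is an explicit substitute for the solution of the adjoint problem used by Evans [8] when $s=1$. For $s=1$ the last integral diverges logarithmically, in agreement with [3].

### 3.2. A weighted interpolation inequality

We call $\Pi=Y^{(j_1)}\cdots Y^{(j_m)}$ a monomial of *weight* $\sum_i(j_i+1)$.

**Lemma 3.3.** *Let $W\in C^{s+1}(\mathbb R)$ and $Y=W'$. Suppose that $Y,\dots,Y^{(s)}$ are bounded and that $g=e^{-W}$ decays exponentially. Let $\Pi$ have weight $k\in\{1,\dots,s+1\}$, with all $j_i<s$. Then for all $\theta,\lambda>0$,*
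$$\lambda^{k-s-1}\int g|\Pi||Y^{(s)}|\le\theta\int g|Y^{(s)}|^2+C(s,\theta)\int g\,\big(Y^{2s+2}+\lambda^{-2s-2}\big).$$

*Proof.* Put $p_j=(2s+2)/(j+1)$ and $B_j=(\int g|Y^{(j)}|^{p_j})^{1/(2s+2)}$. The norm of $Y^{(j)}$ in $L^{p_j}(g\,dx)$ is then $B_j^{j+1}$.

For $1\le j\le s-1$ we have $p_j>2$. Integration by parts and $g'=-Yg$ give
$$B_j^{2s+2}\le(p_j-1)\int g|Y^{(j-1)}||Y^{(j)}|^{p_j-2}|Y^{(j+1)}|+\int g|Y||Y^{(j-1)}||Y^{(j)}|^{p_j-1}.$$
Both integrands have total weight $2s+2$, so Hölder's inequality applies and yields
$$B_j^{2j+2}\le CB_{j-1}^jB_{j+1}^{j+2}+B_0B_{j-1}^jB_j^{j+1}.$$
By Young's inequality, $B_j\le\theta'B_{j+1}+C_{\theta'}(B_{j-1}+B_0)$ for every $\theta'>0$. Induction on $j$ removes the term $B_{j-1}$. Chaining the resulting inequalities, we obtain
$$B:=\max_{j<s}B_j\le\theta'B_s+C_{\theta'}B_0\qquad\text{for every }\theta'>0. \tag{3.1}$$

Let $\nu=\lambda^{-1}(\int g)^{1/(2s+2)}$. By Hölder's and Young's inequalities, the left-hand side of the assertion is at most
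$$\nu^{s+1-k}B^kB_s^{s+1}\le\tfrac\theta2B_s^{2s+2}+C_\theta\big(\nu^{2s+2}+B^{2s+2}\big).$$
We conclude by (3.1) with $\theta'$ small. ∎

### 3.3. A lower estimate with logarithmic loss

A *window* consists of a point $x_0$, a number $\tau\ge1$, and times $0\le t_1<t_2\le T$ with $t_2-t_1\le\tau$. Given a window, put $t_0=t_2+\tau$ and define, for $0\le t\le t_2$,
$$\Phi(t)=\big(S_{t_0-t}U(t)\big)(x_0),\qquad \varphi^0(x,t)=\min_{|p|\le2}\big\{p(x-x_0)+(t_0-t)f(p)\big\}.$$
The minimizing $p$ is the projection of $(f')^{-1}\big((x_0-x)/(t_0-t)\big)$ onto $[-2,2]$, and it equals $\varphi^0_x$. Thus $\varphi^0$ is a $C^{1,1}$ solution of (1.2), with
$$|\varphi^0_x|\le2,\qquad -1/\tau\le\varphi^0_{xx}\le0,\qquad |D^2_{x,t}\varphi^0|\le C/\tau .$$

On the interval where the projection is inactive, $-\varphi^0=(t_0-t)f^*\big((x_0-x)/(t_0-t)\big)$. This interval contains the minimizers that define $\Phi(t)$. Outside it, $U-\varphi^0$ grows at rate at least one. Hence
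$$\min_x(U-\varphi^0)(x,t)=\Phi(t), \tag{3.2}$$
$$(U-\varphi^0)(x,t)\ge\Phi(t)+(|x-x_0|-4\kappa\tau)_+\qquad(t_1\le t\le t_2). \tag{3.3}$$

Fix an even smooth probability density $\rho$ supported in $[-1,1]$, and let $\rho_\lambda=\lambda^{-1}\rho(\cdot/\lambda)$. For $\delta>0$ set
$$\lambda=\sqrt{\delta\tau},\qquad \sigma=\sqrt{\delta/\tau},\qquad \varphi=\rho_\lambda*\varphi^0,\qquad w=U-\varphi-\Phi(t_1),\qquad z=w_x,$$
where the convolution is in $x$. Then $\varphi$ is concave in $x$, and
$$|\varphi-\varphi^0|\le\delta,\qquad |\varphi_x-\varphi^0_x|\le\sigma,\qquad |z|\le3. \tag{3.4}$$

**Lemma 3.4.** *There are constants $c_0>0$ and $\delta_0\ge1$, depending only on $s$ and satisfying $c_0\delta_0^{2s-1}\ge3^{2s-2}$, with the following property. Suppose that $\tau^{-1/2}\le\delta\le\delta_0$ and*
$$|z|^{2s-2}\le c_0\delta^{2s-1}\quad\text{at all points of }\mathbb R\times(t_1,t_2]\text{ where }w\le0. \tag{3.5}$$
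*Then $\Phi(t_2)\ge\Phi(t_1)-C\delta\log(2\tau)$.*

*Proof.* The proof has four steps.

*Step 1: the equation for $w$.* Let
$$h(\zeta)=f(\varphi_x+\zeta)-f(\varphi_x),\qquad r=\varphi_t+f(\varphi_x)+\mathcal L\varphi.$$
Then $w_t=-h(z)-r-\mathcal Lw$. We claim that
$$|r|\le C\sigma^2,\qquad |r_x|\le C\sigma/\tau. \tag{3.6}$$

Write $r_0=\varphi_t+f(\varphi_x)=f(\varphi_x)-\rho_\lambda*f(\varphi^0_x)$. For $|x-x'|\le\lambda$ we have $|\varphi_x(x)-\varphi^0_x(x')|\le2\sigma$. Taylor's formula therefore gives $|r_0|\le C\sigma^2$. Also
$$\partial_xr_0(x)=\int\rho_\lambda(x-x')\big[f'(\varphi_x(x))-f'(\varphi^0_x(x'))\big]\varphi^0_{xx}(x')\,dx',$$
so $|\partial_xr_0|\le C\sigma/\tau$. Next, $|\partial_x^k\varphi|\le C\lambda^{2-k}/\tau$ for $k\ge2$, and
$$\lambda^{2s}\ge\tau^{s/2}\ge\tau. \tag{3.7}$$
Thus $\mathcal L\varphi$ satisfies the same two bounds as $r_0$. This proves (3.6).

*Step 2: the weighted energy.* Define
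$$g=e^{-w/\delta},\qquad \mathcal E=\tfrac12\int gz^2,\qquad N=\int g,\qquad \mathcal F=\mathcal E+\sigma^2N.$$
By (3.3), $g$ decays exponentially in $x$, which justifies the integrations by parts below. Using $g_x=-zg/\delta$, we find for $t_1<t\le t_2$ that
$$\mathcal E'=\int g\Big(z_x-\frac{z^2}{2\delta}\Big)\big(h(z)+r+\mathcal Lw\big),\qquad N'=\frac1\delta\int g\,\big(h(z)+r+\mathcal Lw\big).$$

Consider first the terms containing $h$. Let $H(\zeta)=\int_0^\zeta h$, and let $H_x$ denote its $x$-derivative at fixed $\zeta$. Then $|H_x(\zeta)|\le\kappa\zeta^2/(2\tau)$. The error formula for the trapezoidal rule and $h''\ge1$ give
$$z\Big(H(z)-\frac z2h(z)\Big)=-\frac z2\int_0^z\zeta(z-\zeta)h''(\zeta)\,d\zeta\le-\frac{z^4}{12}.$$
Since $h(z)z_x=\partial_x[H(z)]-H_x(z)$, it follows that
$$\int g\Big(z_x-\frac{z^2}{2\delta}\Big)h(z)=\frac1\delta\int gz\Big(H(z)-\frac z2h(z)\Big)-\int gH_x(z)\le-\frac1{12\delta}\int gz^4+\frac\kappa\tau\mathcal E.$$
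Using $h(z)\le f'(\varphi_x)z+\kappa z^2/2$ and $\varphi_{xx}\le0$, we also get
$$\frac{\sigma^2}\delta\int g\,h(z)\le\sigma^2\int gf''(\varphi_x)\varphi_{xx}+\frac\kappa\tau\mathcal E\le\frac\kappa\tau\mathcal E.$$

After one integration by parts, the terms of $\mathcal F'$ containing $r$ add up to
$$\int g\Big(\frac{z^2}{2\delta}r-zr_x+\frac{\sigma^2}{\delta}r\Big)\le\frac C\tau\mathcal F,$$
by (3.6) and $\sigma^2/\delta=1/\tau$.

*Step 3: the hyperviscous terms.* Let $Y=z/\delta$. Since $g_x=-Yg$,
$$\partial_x^{s-1}\big[g(Y_x-\tfrac12Y^2)\big]=g\,(Y^{(s)}+P),\qquad \partial_x^{s-1}g=g\,Q.$$
Here $P$ and $Q$ are fixed linear combinations of monomials of weights $s+1$ and $s-1$, respectively, and neither contains $Y^{(s)}$. We integrate by parts $s-1$ times and use $\sigma^2=\delta^2\lambda^{-2}$. The terms of $\mathcal F'$ containing $\mathcal Lw$ then add up to
$$-\delta^2\int g\Big(|Y^{(s)}|^2+(P+\lambda^{-2}Q)Y^{(s)}\Big).$$
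By Lemma 3.3 and (3.7), this is at most
$$C_1\delta^2\int g\,\big(Y^{2s+2}+\lambda^{-2s-2}\big)\le C_1\delta^{-2s}\int gz^{2s+2}+\frac{C_1}\tau\sigma^2N,$$
where $C_1$ depends only on $s$. Together with Step 2, this gives
$$\mathcal F'\le\frac C\tau\mathcal F+\int gz^4\Big(C_1\delta^{-2s}z^{2s-2}-\frac1{12\delta}\Big). \tag{3.8}$$
We now set $c_0=1/(12C_1)$ and choose $\delta_0$ as in the statement.

*Step 4: conclusion.* By (3.5), the last integrand in (3.8) is nonpositive where $w\le0$. Elsewhere $g\le1$. Furthermore, (2.4), (3.2) and $|\varphi^0_t|\le C$ give $\Phi(t)\ge\Phi(t_1)-C\tau$. By (3.3), $w\ge|x-x_0|-C\tau$, and hence $\int_{\{w>0\}}g\le C\tau$. Since $\delta^{-2s}\le\tau^s$, we obtain
$$\mathcal F'\le\frac C\tau\mathcal F+C\tau^{s+1}.$$
We have $\mathcal F\le CN$. The function $N$ is continuous up to $t_1$, and $N(t_1)\le C\tau$ by (3.3) and (3.4). Gronwall's lemma gives $\mathcal F(t_2)\le C\tau^{s+2}$.

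Let $\bar x$ attain the minimum in (3.2) at time $t_2$. For $|x-\bar x|\le\delta$ we have $w(x,t_2)\le\Phi(t_2)-\Phi(t_1)+4\delta$. Therefore
$$\mathcal F(t_2)\ge\sigma^2N(t_2)\ge c\,\tau^{-2}\exp\Big(\frac{\Phi(t_1)-\Phi(t_2)}{\delta}\Big).$$
Taking logarithms finishes the proof. ∎

**Corollary 3.5.** *For $0\le t_1<t_2\le T$,*
$$U(t_2)\ge S_{t_2-t_1}U(t_1)-C\log^2(2+t_2-t_1).$$

*Proof.* Let $\Psi(t)=S_{t_2-t}U(t)$. On the interval $[\max\{t_1,t_2-1\},t_2]$, the function $\Psi$ drops by at most $C$, by (2.4) and (2.5).

For each $j\ge0$ with $t_2-2^j>t_1$, apply Lemma 3.4 to the time interval $[\max\{t_1,t_2-2^{j+1}\},\,t_2-2^j]$, with $\tau=2^j$ and $\delta=\delta_0$. Condition (3.5) holds because $|z|\le3$. Thus $\Psi$ drops by at most $C(j+1)$ on this interval. Summing over $j$ gives the assertion. ∎

### 3.4. Slopes of flat solutions

The next lemma says that a potential which is nearly constant on a large box has a small slope. It will be used twice.

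**Lemma 3.6.** *Let $R\ge2$ and $\Lambda\ge1$. Let $V$ be the potential of a solution $v=V_x$ on $[-R^2,0]$, with $\varepsilon=1$ and a normalized flux $f$. Suppose that $|v|\le3$ everywhere and $|V|\le\Lambda$ on $[-R^2,R^2]\times[-R^2,0]$. Then*
$$|v(0,0)|\le C\Lambda^{1/2}R^{-1/(8s)}.$$

*Proof.* Let $\chi(x)=1/\cosh(x/R)$, so that $|\chi^{(k)}|\le C_kR^{-k}\chi$. Put
$$E(t)=\int\chi v^2,\qquad D(t)=\int\chi|\partial_x^sv|^2.$$

*Step 1: a time average.* Test (1.4) with $\chi$ and use $f(v)\ge v^2/2$. Since $|V|\le\Lambda+3|x|$ everywhere, $\int\chi|V|\le CR\Lambda$. Also $|\int\chi\mathcal LV|\le CR^{2-2s}$. Hence
$$\int_{-R^2}^0E\,dt\le CR\Lambda. \tag{3.9}$$

*Step 2: a local energy inequality.* Test (1.3) with $\chi v$. With $q(v)=\int_0^v\zeta f'(\zeta)\,d\zeta$, we get
$$\tfrac12E'=\int\chi'q(v)-\int\partial_x^s(\chi v)\,\partial_x^sv.$$
We apply Leibniz's rule and the usual interpolation inequalities on intervals of length $R$, on which $\chi$ varies by a bounded factor. This gives
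$$E'\le-D+CR^{-2s}E+CR^{-1}\int\chi|v|^3. \tag{3.10}$$

Divide $\mathbb R$ into intervals $I$ of length $\ell\le R$. If $I\subset[-R^2,R^2]$, the rescaled Sobolev inequality for $V$ gives
$$\|v\|_{L^\infty(I)}\le C\Lambda/\ell+C\ell^{s-1/2}\|\partial_x^sv\|_{L^2(I)}.$$
If the first term on the right is the larger one, then $\int_I|v|^3\le C\Lambda\ell^{-1}\int_Iv^2$. Otherwise,
$$\int_I|v|^3\le3\ell\|v\|_{L^\infty(I)}^2\le C\ell^{2s}\int_I|\partial_x^sv|^2.$$
The remaining intervals lie in $\{|x|\ge R^2-R\}$ and contribute at most $Ce^{-R}$ to (3.10). Choose $\ell=cR^{1/(2s)}$, with $c$ so small that the derivative terms are absorbed by $D$. Then
$$E'\le C\Lambda R^{-1-1/(2s)}E+Ce^{-R}. \tag{3.11}$$

By (3.9), $E(t_*)\le C\Lambda/R$ for some $t_*\in(-R^2,-1]$. Integrating (3.11) from $t_*$ and using (3.9) again, we obtain
$$E(t)\le C\theta^2\quad\text{for }-1\le t\le0,\qquad\text{where }\theta=\Lambda R^{-1/(4s)}.$$

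*Step 3: the pointwise bound.* If $\theta\ge1$, the assertion follows from $|v|\le3$. Otherwise we restart (2.1) at time $-\theta$. Since $\int K_\theta^2/\chi\le C\theta^{-1/(2s)}$,
$$|v(0,0)|\le C\theta^{-1/(4s)}E(-\theta)^{1/2}+C\theta^{1-1/(2s)}\le C\theta^{1/2}.$$
This is the required estimate. ∎

### 3.5. Removal of the logarithm

Condition (3.5) concerns only the points where $w\le0$. We now show that $U$ is nearly affine around such points. This permits a small value of $\delta$ in Lemma 3.4.

**Lemma 3.7.** *For every window with $t_1\ge\tau$,*
$$\Phi(t_2)\ge\Phi(t_1)-C\tau^{-1/(64s)}\log(2\tau).$$

*Proof.* For $\tau$ below any fixed $\tau_0(s,\kappa)$, the assertion follows from Lemma 3.4 with $\delta=\delta_0$. Let $\tau$ be large, and put
$$\delta=\tau^{-1/(64s)},\qquad \Lambda=\log^2(2\tau).$$
It suffices to verify (3.5). Fix $(\bar x,\bar t)$ with $t_1<\bar t\le t_2$ and $w(\bar x,\bar t)\le0$.

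*Step 1: two barriers.* Let $\psi_-=\varphi^0+\Phi(t_1)$. For $t\in[t_1-\tau,t_2]$ we have $\Phi(t)\ge\Phi(t_1)-C\Lambda$. This follows from Lemma 3.1 if $t<t_1$, and from Corollary 3.5 if $t>t_1$. By (3.2) and (3.4),
$$U\ge\psi_--C\Lambda\ \text{ on }\mathbb R\times[t_1-\tau,t_2],\qquad U(\bar x,\bar t)\le\psi_-(\bar x,\bar t)+1. \tag{3.12}$$

Let $y$ be a minimizer in the formula for $(S_\tau U(\bar t-\tau))(\bar x)$. For $t>\bar t-\tau$ put
$$\psi_+(x,t)=U(y,\bar t-\tau)+(t-\bar t+\tau)\,f^*\Big(\frac{x-y}{t-\bar t+\tau}\Big).$$
This is a classical solution of (1.2). Lemma 3.1 and Corollary 3.5 give
$$U\le\psi_++C\ \text{ on }\mathbb R\times(\bar t-\tau,\bar t\,],\qquad \psi_+(\bar x,\bar t)\le U(\bar x,\bar t)+C\Lambda. \tag{3.13}$$

*Step 2: flatness.* Let $p_\pm=\partial_x\psi_\pm(\bar x,\bar t)$, so that $|p_\pm|\le2$. By (3.12) and (3.13), the function $d=(\psi_+-\psi_-)(\cdot,\bar t)$ satisfies
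$$d\ge-C\Lambda,\qquad d(\bar x)\le C\Lambda,\qquad d''\le2/\tau.$$
Hence $|p_+-p_-|=|d'(\bar x)|\le C\sqrt{\Lambda/\tau}$. The time derivatives $-f(p_\pm)$ are equally close.

Consider the box
$$\mathcal B=\big\{|x-\bar x|\le(1+2\kappa)\sqrt\tau,\ \ 0\le\bar t-t\le\sqrt\tau\big\}.$$
On $\mathcal B$ the second derivatives of $\psi_\pm$ are bounded by $C/\tau$. Each barrier is therefore within $C$ of its tangent plane at $(\bar x,\bar t)$, and the two planes differ by at most $C\Lambda$. If $A$ denotes the tangent plane of $\psi_-$, then (3.12) and (3.13) give $|U-A|\le C\Lambda$ on $\mathcal B$.

*Step 3: the slope.* Define
$$V(x,t)=(U-A)\big(\bar x+x+f'(p_-)t,\ \bar t+t\big).$$
It solves (1.4) with $\varepsilon=1$ and the normalized flux $f(p_-+v)-f(p_-)-f'(p_-)v$, and $|V_x|\le3$. Lemma 3.6 applies with $R=\tau^{1/4}$. Together with (3.4), it gives
$$|z(\bar x,\bar t)|\le|u(\bar x,\bar t)-p_-|+\sigma\le C\tau^{-1/(32s)}\log(2\tau).$$
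On the other hand, $\delta^{(2s-1)/(2s-2)}\ge\delta^{3/2}=\tau^{-3/(128s)}$. Since $3/128<1/32$, condition (3.5) holds for $\tau\ge\tau_0(s,\kappa)$. ∎

**Proposition 3.8.** *Every normalized solution satisfies*
$$\|U(t)-S_tU_0\|_\infty\le C\qquad(0\le t\le T).$$

*Proof.* The upper bound is Lemma 3.1. For $t\le2$, the lower bound follows from (2.4) and (2.5).

Let $t>2$ and $\Psi(t')=S_{t-t'}U(t')$. By (2.4) and (2.5), $\Psi$ drops by at most $C$ on each of $[0,1]$ and $[t-1,t]$. We divide $[1,t-1]$ into the intervals
$$\big[2^j,\min\{2^{j+1},t/2\}\big],\qquad \big[\max\{t-2^{j+1},t/2\},\,t-2^j\big]\qquad(j\ge0,\ 2^j<t/2).$$
With $\tau=2^j$, each such interval $[t_1,t_2]$ satisfies $t_1\ge\tau$, $t_2-t_1\le\tau$ and $t-t_2\ge\tau$. Lemma 3.7, applied at every $x_0$, gives
$$S_\tau U(t_2)\ge S_{\tau+t_2-t_1}U(t_1)-C(j+1)2^{-j/(64s)}.$$
Applying $S_{t-t_2-\tau}$, we see that $\Psi$ drops by at most $C(j+1)2^{-j/(64s)}$ on $[t_1,t_2]$. These numbers are summable, so $\Psi(t)\ge\Psi(0)-C$. ∎

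## 4. Convergence of the vanishing moment method

We now return to the original variables. From here on, $u$ and $U$ denote the entropy solution of (1.1) and the viscosity solution of (1.2).

### 4.1. Global existence and uniform bounds

**Theorem 4.1.** *Let $s\ge2$ and let Assumption (A) hold. For every $\varepsilon>0$ the solution of (1.3) exists for all time, and*
$$\sup_{t>0}\|u^\varepsilon(t)\|_\infty\le C\|u_0\|_\infty,$$
*where $C$ depends only on $s$ and $b/a$.*

*Proof.* We may assume $u_0\not\equiv0$. Fix $T<T^*$, and let $M$ be the supremum of $|u^\varepsilon|$ on $\mathbb R\times[0,T]$. The substitution (2.3) produces a normalized solution $\tilde u$ with $\sup|\tilde u|=1$. Its initial datum has norm $m=\|u_0\|_\infty/M$. We must show that $m\ge c$.

*Step 1: late times.* Let $R\ge2$ and suppose that $mR^2\le1$. By (2.5), $S_t\widetilde U_0$ is $m$-Lipschitz in $x$ and $(\kappa m^2/2)$-Lipschitz in $t$. Proposition 3.8 then gives, for every $(x,t)$ with $t\ge R^2$,
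$$|\widetilde U-\widetilde U(x,t)|\le C\quad\text{on }[x-R^2,x+R^2]\times[t-R^2,t],$$
with $C$ independent of $R$. By Lemma 3.6, $|\tilde u(x,t)|\le CR^{-1/(8s)}$. We fix $R=R(s,\kappa)$ so that this bound is at most $1/2$.

*Step 2: early times.* The normalized flux satisfies $|f(\tilde u)|\le\kappa|\tilde u|/2$. By (2.1), there is $\theta=\theta(s,\kappa)>0$ such that $\|\tilde u(t)\|_\infty$ grows by at most the factor $2\|K\|_{L^1}$ on each time interval of length $\theta$. Since $R$ is now fixed, $\|\tilde u(t)\|_\infty\le Cm$ for $t\le R^2$.

If $m$ were smaller than a suitable $c(s,\kappa)$, the two steps would give $\sup|\tilde u|\le1/2$, a contradiction. Hence $M\le C\|u_0\|_\infty$. This bound does not depend on $T$, so $T^*=\infty$. ∎

**Remark 4.2.** (a) Theorem 4.1 verifies hypothesis (1.5) of [18] for the fluxes in [A1]. The data need not be periodic, decaying, continuous or of bounded variation.

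(b) Replacing $f$ by $f(k+\cdot)$ gives $\|u^\varepsilon(t)-k\|_\infty\le C\|u_0-k\|_\infty$ for every constant $k$. Consequently, [A1] is needed only on the interval $\{|v-k|\le C\|u_0-k\|_\infty\}$.

### 4.2. Rates of convergence

For $u_0\not\equiv0$ put
$$M_0=\|u_0\|_\infty,\qquad \ell_\varepsilon=\Big(\frac{\varepsilon}{aM_0}\Big)^{1/(2s-1)}.$$

**Theorem 4.3.** *Let $s\ge2$ and let Assumption (A) hold.*

(i) *For all $\varepsilon>0$,*
$$\sup_{x\in\mathbb R,\ t\ge0}|U^\varepsilon(x,t)-U(x,t)|\le CM_0\ell_\varepsilon .$$

(ii) *For every compact set $\mathcal K\subset\mathbb R\times(0,\infty)$ and all $\varepsilon\le1$,*
$$\|u^\varepsilon-u\|_{L^2(\mathcal K)}\le C(\mathcal K,f,s,M_0)\,\varepsilon^{1/(4s-2)}.$$

(iii) *As $\varepsilon\to0$, $u^\varepsilon\to u$ in $L^p_{\rm loc}(\mathbb R\times[0,\infty))$ for every $p<\infty$.*

*Proof.* By Theorem 4.1 we may use (2.3) with $M=CM_0$ on every time interval. Then (i) is Proposition 3.8.

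For (ii), let $e=U^\varepsilon-U$. Uniform convexity and the two equations give, almost everywhere,
$$\frac a2|u^\varepsilon-u|^2\le f(u^\varepsilon)-f(u)-f'(u)e_x=-e_t-f'(u)e_x-\varepsilon\mathcal LU^\varepsilon .$$
Multiply by a nonnegative $\zeta\in C_c^\infty(\mathbb R\times(0,\infty))$ that equals one on $\mathcal K$, and integrate by parts. We obtain
$$\frac a2\iint\zeta|u^\varepsilon-u|^2\le\sup|e|\Big(\iint|\zeta_t|+\int_0^\infty{\rm TV}_x\big(\zeta f'(u)\big)\,dt\Big)+\varepsilon\sup|u^\varepsilon|\iint|\partial_x^{2s-1}\zeta|.$$
The total variation term is finite by Oleinik's inequality and the boundedness of $u$. Now (i) and Theorem 4.1 give (ii).

Assertion (iii) follows from (ii) and Theorem 4.1. ∎

The last theorem shows that both rates are exact.

**Theorem 4.4.** *Suppose that $u(\cdot,t)$ has a jump at $x_*$ for some $t>0$. Then for every open interval $I\ni x_*$,*
$$\liminf_{\varepsilon\to0}\ \ell_\varepsilon^{-1}\|U^\varepsilon(t)-U(t)\|_{L^\infty(I)}>0,\qquad \liminf_{\varepsilon\to0}\ \ell_\varepsilon^{-1}\|u^\varepsilon(t)-u(t)\|_{L^2(I)}^2>0 .$$

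*Proof.* Let $J>0$ be the size of the jump. By Theorem 4.1, (2.3) and (2.4), we have $|u^\varepsilon_x(\cdot,t)|\le CM_0/\ell_\varepsilon$ for small $\varepsilon$. Choose $h=\gamma\ell_\varepsilon$, with $\gamma=\gamma(J,M_0,s,\kappa)>0$ so small that $u^\varepsilon(\cdot,t)$ varies by at most $J/4$ on $[x_*-h,x_*+h]$.

The second difference of $U^\varepsilon(\cdot,t)$ at $x_*$ with step $h$ has modulus at most $Jh/4$. That of $U(\cdot,t)$ has modulus $(J+o(1))h$. Hence $\|U^\varepsilon(t)-U(t)\|_{L^\infty(I)}\ge Jh/8$ for small $\varepsilon$.

Likewise, $|u^\varepsilon-u|\ge J/8$ on at least one of the intervals $(x_*-h,x_*)$ and $(x_*,x_*+h)$. This gives the second assertion. ∎

**Remark 4.5.** (a) By Fatou's lemma, the rate in Theorem 4.3(ii) is exact whenever the interior of $\mathcal K$ meets a shock during a set of times of positive measure. This happens for smooth data as well.

(b) For the vanishing moment method proper, $s=2$, the exact rates are $\varepsilon^{1/3}$ for the potential and $\varepsilon^{1/6}$ in $L^2$. In contrast with the case $s=1$, there is no logarithmic factor.

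## 5. Concluding Comments

### 5.1. Shock layers

The length $\ell_\varepsilon$ is the natural width of a hyperviscous shock layer. Theorem 4.3(i) says that the total error in the potential is no larger than the error made by smoothing a single shock over this width, however many shocks form and merge. Theorem 4.1 says that the overshoots they produce do not accumulate.

The overshoots themselves cannot be excluded. Since $\int x^2K=0$, the kernel changes sign and $\|K\|_{L^1}>1$. Small data with the sign pattern of $K$ show that the constant in Theorem 4.1 is at least $\|K\|_{L^1}$.

### 5.2. Open problems

Our results are confined to one space dimension. In higher dimensions the analogue of $h(z)z_x$ in Step 2 of Lemma 3.4 is no longer a total derivative up to lower order terms, and we obtain no sign for it.

Convexity is also essential to the proof. For nonconvex fluxes, fourth order regularizations can produce shocks that violate the entropy condition [12, 16]. We have not treated convex fluxes for which $f''$ vanishes, or large data when $f''$ is unbounded.

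Finally, it would be useful to have a discrete version of Lemma 3.4, which could remove the boundedness hypothesis for spectral viscosity methods. The obstacle is that the Fourier projection is nonlocal, while our weight is sharply localized.
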